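\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{TheoremA}{Theorem A (Rigidity from one ball)}
\newtheorem*{TheoremB}{Theorem B (Trichotomy)}
\newtheorem*{CorollaryC}{Corollary C (Sublinear rigidity)}
\numberwithin{equation}{section}

\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Bx}{Box}
\newcommand\R{\mathbf R}
\newcommand\Z{\mathbf Z}
\newcommand\Q{\mathbf Q}
\newcommand\F{\mathcal F}
\newcommand\hyp{\mathbf H}

\begin{document}

\title{Rigidity of the solvable Baumslag-Solitar groups\\ from a single ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

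The polynomial growth theorem of Gromov \cite{Gromov} has a finitary form:
one large ball of small volume already forces a group to be virtually
nilpotent \cite{ShalomTao}, \cite{BGT}. We prove a theorem of this kind for
a family of solvable groups of exponential growth, the groups
$$\BS(1,n)=\langle a,t \mid tat^{-1}=a^n\rangle, \qquad n\ge 2.$$

Farb and Mosher \cite{FM2} proved that a finitely generated group
quasi-isometric to $\BS(1,n)$ is, modulo a finite normal subgroup,
abstractly commensurable to $\BS(1,n)$. We replace the quasi-isometry by a
map defined on one ball, and we allow its additive error to be proportional
to the radius. Let $X_n$ be the standard 2-complex on which $\BS(1,n)$ acts
properly and cocompactly (\S\ref{s:geometry}).

\begin{Definition}[local quasi-isometry]
Let $K\ge1$, $C\ge0$. A \emph{local $(K,C)$-quasi-isometry of radius $R$}
between pointed metric spaces $(X,o)$, $(X',o')$ is a pair of base point
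preserving maps $f\colon B(o,R)\to X'$ and $\bar f\colon B(o',R)\to X$ such
that:
\begin{itemize}
\item each map takes points at distance $d$ to points at distance at most
$Kd+C$;
\item $\bar ff$ and $f\bar f$ move points by at most $C$, wherever they are
defined.
\end{itemize}
\end{Definition}

Constant maps satisfy this definition with $C=R$, whatever the spaces. Our
main theorem says that a small multiple of $R$ already gives rigidity.
Finite groups count as virtually cyclic.

\begin{TheoremA}
There is an absolute constant $\kappa\ge1$ with the following property. Let
$G$ be a group with the word metric of any finite generating set. Suppose
that, for some $n\ge2$, there is a local $(K,C)$-quasi-isometry between $G$
and $X_n$ of radius
$$R\ \ge\ (2K)^\kappa\,(C+\log n).$$
Then either $G$ is virtually cyclic, or $G$ has a finite index subgroup
isomorphic to $\BS(1,m)$ for some $m\ge2$.
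\end{TheoremA}

The radius does not depend on the number of generators, and $G$ is not
assumed to be finitely presented. The first alternative is needed because
$\BS(1,n)$ is residually finite.

We also determine how much error it takes to lose track of $n$. Let
$E_K(R)$ be the infimum of those $C$ for which there is a local
$(K,C)$-quasi-isometry of radius $R$ between $G$ and $X_n$.

\begin{TheoremB}
Let $G$ be a finitely generated group and let $n\ge2$. Exactly one of the
following holds.
\begin{enumerate}
\item $G$ is virtually $\BS(1,m)$, where $m,n$ are powers of a common
integer. For every large enough $K$, the function $E_K$ is bounded.
\item $G$ is virtually $\BS(1,m)$, where $m,n$ are not powers of a common
integer. For every large enough $K$ we have $E_K(R)\asymp\log R$ as
$R\to\infty$.
\item $G$ is not virtually $\BS(1,m)$ for any $m$. For every $K$ we have
$(2K)^{-\kappa-1}R\le E_K(R)\le R$ for all large $R$.
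\end{enumerate}
Here $m$ ranges over integers $\ge2$.
\end{TheoremB}

The theorem of Farb and Mosher, together with their classification
\cite{FM1}, follows from the case of bounded $E_K$.

Theorem B settles the rigidity of $\BS(1,n)$ under Cornulier's sublinear
bilipschitz equivalences \cite{CornulierSBE}. Let $u\ge1$ be a nondecreasing
function with $u(2r)=O(u(r))$ and $u(r)=o(r)$. Two pointed spaces are
\emph{$O(u)$-equivalent} if there are $K$ and globally defined maps
$f,\bar f$ which restrict, for every $R$, to a local
$(K,O(u(R)))$-quasi-isometry of radius $R$. They are \emph{sublinearly
bilipschitz equivalent} if this holds for some $u$.

\begin{CorollaryC}
A finitely generated group is sublinearly bilipschitz equivalent to
$\BS(1,n)$ if and only if it is virtually $\BS(1,m)$ for some $m\ge2$.
Given $u$, the finitely generated groups $O(u)$-equivalent to $\BS(1,n)$ are
all abstractly commensurable to $\BS(1,n)$ if and only if
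$$\liminf_{r\to\infty}\ u(r)/\log r=0.$$
\end{CorollaryC}

\paragraph*{Comparison with earlier work}
The theorem of \cite{FM2} has been extended to other solvable groups in
\cite{FM3}, \cite{TabackWhyte} and \cite{EFW}, among other papers, and a
recent preprint \cite{OpenAI} treats the class of all virtually polycyclic
groups. For $\BS(1,n)$ itself, Dymarz \cite{Dymarz} described the locally
compact envelopes, and Nairne \cite{Nairne} extended the classification of
\cite{FM1} to quasi-isometric embeddings. These results concern global maps
with bounded additive error. Cornulier \cite{CornulierSBE} proved sublinear
rigidity for free groups and surface groups, by means of their Gromov
boundaries. The growth of quasi-isometry constants between balls was studied
by Shchur \cite{Shchur}.

\subsection*{Outline of the paper}

\paragraph*{Section \ref{s:geometry}: The geometry of $X_n$ at a given
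scale.} We rescale so that the additive error is $1$, and record estimates
which are uniform in the scale.

\paragraph*{Section \ref{s:local}: Local quasi-isometries respect height.}
A winding number argument shows that local quasi-isometries between the
spaces $X_m$, $X_n$ preserve horocycles, heights and tree distances, with an
error independent of the radius. This is a local counterpart of the
description of quasi-isometries in \cite{FM1}.

\textsl{Important point:} The proof in \cite{FM2} studies the action of $G$
on two boundaries of $X_n$. Under our hypothesis $G$ may be finite, and
there are no such actions. We use instead that a ball contains exponentially
long pieces of horocycles. They are much longer than the number of local
configurations in $G$, so configurations must repeat along them.

\paragraph*{Section \ref{s:forks}: The graph of forks.} We describe
branching horocycles by a graph on which all of $G$ acts. A repetition in
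this graph gives an element $a$ which translates along a horocycle. The
argument is in the spirit of the finitary theorem on groups of linear growth
\cite{WilkieDries}.

\paragraph*{Section \ref{s:height}: An exact height function.} By comparing
$a$ with its conjugates, we replace the height by a function which is
exactly additive on a ball of $G$.

\paragraph*{Section \ref{s:proof}: Finishing the proof of Theorem A.} This
function exhibits a finite index subgroup of $G$ as a quotient of an
ascending HNN extension of a virtually cyclic group.

\paragraph*{Section \ref{s:log}: The logarithmic threshold.} We compare
$X_m$ with $X_n$, and deduce Theorem B and Corollary C.

\paragraph*{Section \ref{s:comments}: Final comments.} We explain why
asymptotic cones do not suffice.

\section{The geometry of $X_n$ at a given scale}
\label{s:geometry}

\subsection{The complex $X_n$}

Let $T_n$ be the tree in which each vertex has one edge going down and $n$
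edges going up, all of length $\log n$. Let $h$ be the height function, of
slope $1$, which vanishes at a base vertex $v_0$. If $v\wedge w$ denotes the
lowest point of the segment $[v,w]$, then
\begin{equation}\label{e:tree}
d(v,w)=h(v)+h(w)-2h(v\wedge w).
\end{equation}
If $v,w$ are joined by a chain of points with steps $\le r$ and heights
$\ge y$, then
\begin{equation}\label{e:chain}
h(v\wedge w)\ge y-r .
\end{equation}

The space $X_n$ is $T_n\times\R$ with the path metric given by
$dh^2+e^{-2h}dx^2$, and base point $o=(v_0,0)$. Over each vertical line of
$T_n$ lies a copy of $\hyp^2$. The group $\BS(1,n)$ acts properly and
cocompactly by isometries on $X_n$ \cite{FM1}. We write $p=(v(p),x(p))$,
$h(p)=h(v(p))$ and $d_T(p,q)=d(v(p),v(q))$. The lines $\{v\}\times\R$ are the
\emph{horocycles}.

\subsection{Rescaling}

Let $s\ge\max(1,\log n)$ and put $N=e^s$. In
\S\S\ref{s:local}--\ref{s:proof} all distances and heights are divided by
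$s$, while the coordinate $x$ is unchanged. Edges of $T_n$ then have length
$\le1$, and so does an arc of $\{v\}\times\R$ on which $x$ varies by at most
$N^{h(v)}$. We have
\begin{gather}
d_T(p,q)\le d(p,q),\qquad |x(p)-x(q)|\le N^{h(p)+d(p,q)},\label{e:lower}\\
d(p,q)\le d_T(p,q)+2\log_N\bigl(1+N^{-h(p)}|x(p)-x(q)|\bigr).\label{e:upper}
\end{gather}
For \eqref{e:lower}, integrate along a geodesic. For \eqref{e:upper}, recall
that the ends of a horocyclic arc of length $y$ in $\hyp^2$ are at distance
$2\sinh^{-1}(y/2)\le2\log(1+y)$.

The ball $B(o,r)$, $r\ge1$, projects to at most $N^{r+3}$ edges and into the
interval $[-N^r,N^r]$. Cutting this interval into pieces of length at most
$N^{-r}$, we see that
\begin{equation}\label{e:cover}
B(o,r)\text{ is covered by at most $N^{3r+5}$ sets of diameter $\le3$.}
\end{equation}

\paragraph*{Convention on constants.}
In \S\S\ref{s:local}--\ref{s:proof}, $O(1)$ is a quantity whose absolute
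value is bounded by a universal polynomial in $K$, and $O(y)$ means
$O(1)\cdot y$. Similarly $O_r(1)$ is bounded by a universal polynomial in $K$
and $r$. These bounds never depend on $n$, $s$, $R$ or $G$.

\section{Local quasi-isometries respect height}
\label{s:local}

Let $X,X'$ be the spaces $X_m,X_n$, rescaled by the same
$s\ge\max(1,\log m,\log n)$, and let $T,T'$ be their trees. In this section
the base points $o,o'$ are arbitrary, and $(\phi,\psi)$ is a local
$(K,K)$-quasi-isometry of radius $R$ between $(X,o)$ and $(X',o')$.

\begin{proposition}\label{p:local}
There is $A=O(1)$ such that for all $p,q\in B(o,R/A)$,
$$h(\phi p)-h(o')=h(p)-h(o)+O(1),\qquad d_T(\phi p,\phi q)=d_T(p,q)+O(1).$$
\end{proposition}

Put $r=R/A$. We may assume $r\ge1$, since otherwise there is nothing to
prove. The arguments below take place within distance $O(r)$ of the base
points, and $A$ is chosen so that all the maps in them are defined.

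\subsection{Horocycles}

\begin{lemma}\label{l:horocycle}
If $p,q\in B(o,r)$ lie on one horocycle, then $d_T(\phi p,\phi q)=O(1)$.
\end{lemma}

\begin{proof}
Moving the points slightly, assume that $v=v(p)$ is not a vertex. Let
$\sigma$ be the horocyclic arc from $p$ to $q$; it lies in $B(o,O(r))$.

\paragraph*{Step 1: Winding numbers.}
Define $P\colon X\to\R^2$ by $P(z)=(\pm d(v(z),v),\,x(z))$, where the sign
records the component of $T-\{v\}$ containing $v(z)$. For $y\in\sigma$ and
$b\ge1$ we claim:
\begin{equation}\label{e:convex}
\text{if $P(y)$ is in the convex hull of $P(B(z,b))$, then $d(z,y)\le7b$.}
\end{equation}
Indeed the ball is connected, so it contains points $z_1,z_2$ with
$v(z_1)=v$ and $x(z_2)=x(y)$. By \eqref{e:lower} we have
$|x(z_1)-x(y)|\le N^{h(v)+2b}$, and so $d(z_1,y)\le4b+2$ by \eqref{e:upper}.

Averaging $P\psi$ with a partition of unity gives a continuous map
$\Psi\colon B(o',R)\to\R^2$ such that $\Psi(z)$ lies in the convex hull of
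$P(B(\psi z,2K))$. If $\Psi(z)=P(y)$ with $y\in\sigma$, then
$d(\psi z,y)\le14K$ by \eqref{e:convex}, and hence
$$d(z,\phi y)<r_0:=17K^2.$$
So for a loop $\gamma$ which stays at distance $\ge r_0$ from $\phi y$, the
winding number $w_y(\gamma)$ of $\Psi\gamma$ around $P(y)$ is defined.

Write $\phi p=(v',x')$, and put
$$I_b=[x'-N^{h(v')+b},\,x'+N^{h(v')+b}],\qquad \Bx(b)=B(v',b)\times I_b.$$
The interior of $\Bx(b)$ contains the open $b$-ball around $\phi p$, and
$\Bx(b)\subset B(\phi p,3b+2)$. Choose $r_1=O(r)$ so large that the interior
of $\Bx(r_1)$ contains the $r_0$-neighborhood of $\phi(\sigma)$, as well as
the loop $\gamma'$ of the next step.

\paragraph*{Step 2: A rectangle with $w_p\ne0$.}
In a hyperbolic plane through $p$, let $\gamma$ be the boundary of the
rectangle $|h-h(p)|\le b$, $|x-x(p)|\le N^{h(p)+b}$. Its points are at
distance between $b$ and $3b+2$ from $p$, and $P\gamma$ winds once around
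$P(p)$. Cut $\gamma$ into arcs of length $\le1$, apply $\phi$ to their
endpoints, and join the images by geodesics. This gives a loop $\gamma'$ with
$d(\gamma'(t),\phi\gamma(t))=O(1)$ for all $t$. Both $\Psi\gamma'(t)$ and
$P\gamma(t)$ lie in the convex hull of $P(B(\gamma(t),O(1)))$. If $b=O(1)$ is
large enough, then $\gamma'$ misses $\Bx(r_0)$, and by \eqref{e:convex} the
linear homotopy from $\Psi\gamma'$ to $P\gamma$ misses $P(p)$. Thus
$w_p(\gamma')=\pm1$.

The complement of the interior of $\Bx(r_0)$ in $\Bx(r_1)$ deformation
retracts, coordinate by coordinate, to the frontier of $\Bx(r_0)$. This
frontier consists of two copies of the finite tree $B(v',r_0)$, with
corresponding leaves joined by arcs. Its first homology is generated by the
loops $\partial(\Lambda\times I_{r_0})$, where $\Lambda$ is a segment between
two leaves. Hence $w_p(\partial(\Lambda\times I_{r_0}))\ne0$ for some such
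$\Lambda$.

\paragraph*{Step 3: Steering the rectangle away from $\phi q$.}
Suppose that $d_T(\phi p,\phi q)>2r_0+1$. Prolong $\Lambda$ to a segment
$\Lambda'$ whose two ends are at distance $r_1$ from $v'$. Each prolongation
meets a vertex within $r_0+1$ of $v'$. There it has at least two ways to
continue, and we take one which does not lead toward $v(\phi q)$. Then all of
$\Lambda'$ is at distance $>r_0$ from $v(\phi q)$.

Let $\gamma''=\partial(\Lambda'\times I_{r_1})$. The annulus between the two
rectangles misses the interior of $\Bx(r_0)$, so $w_p(\gamma'')\ne0$. The
large rectangle misses $B(\phi q,r_0)$, so $w_q(\gamma'')=0$. But
$w_y(\gamma'')$ is defined for every $y\in\sigma$, and is therefore constant
along $\sigma$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{p:local}}

Adding a constant to $h$ and changing $x$ affinely, we may assume that $h$
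and $x$ vanish at both base points. Put $F(v)=v(\phi(v,0))$. Let
$\xi=N^{br}$, where $b=O(1)$ is large. The bound in Lemma \ref{l:horocycle}
is independent of the radius, so after increasing $A$ we may use it, for both
$\phi$ and $\psi$, within distance $O(br)$ of the base points.

For $v\in B(v(o),r)$ let $\Delta(v)=|x(\phi(v,\xi))-x(\phi(v,0))|$. Cut
$\{v\}\times[0,\xi]$ into at most $2\xi N^{-h(v)}$ arcs of length $\le1$. The
images of their endpoints have height $h(Fv)+O(1)$ by the lemma, so
\eqref{e:lower} gives
$$\Delta(v)\le\xi N^{h(Fv)-h(v)+O(1)}.$$
The points $\phi(v,0)$, $\phi(v,\xi)$ are within $O(1)$ of the ends of an arc
of $\{Fv\}\times\R$ on which $x$ varies by $\Delta(v)$. The same argument for
$\psi$ and this arc gives
$$\xi\le\bigl(1+\Delta(v)N^{-h(Fv)}\bigr)N^{h(v)+O(1)}.$$
For large $b$ these inequalities show that
$\Delta(v)=\xi N^{h(Fv)-h(v)+O(1)}$. In particular
$\Delta(v(o))=\xi N^{O(1)}$.

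On the other hand $|\Delta(v)-\Delta(v(o))|\le N^{O(r)}$, with a constant
independent of $b$. This follows from \eqref{e:lower}, because for $x=0,\xi$
the point $\phi(v(o),x)$ has height $O(1)$ and is within $Kr+K$ of
$\phi(v,x)$. For large $b$ the ratio $\Delta(v)/\Delta(v(o))$ is thus between
$1/2$ and $2$, and so $h(Fv)=h(v)+O(1)$. With Lemma \ref{l:horocycle} this
proves the first assertion.

Now $F$ takes a subdivision of $[v,w]$ to a chain with steps $O(1)$ and
heights $\ge h(v\wedge w)-O(1)$. By \eqref{e:chain} and \eqref{e:tree} we get
$d(Fv,Fw)\le d(v,w)+O(1)$, and hence $d_T(\phi p,\phi q)\le d_T(p,q)+O(1)$.
The same inequality for $\psi$ gives the reverse bound. \qed

\section{The graph of forks}
\label{s:forks}

We begin the proof of Theorem A. Rescale $G$ and $X_n$ by
$s=\max(C,1,\log n)$, and let $R$ now denote the rescaled radius. We have a
local $(K,1)$-quasi-isometry $(f,\bar f)$ from $G$ to $X_n$, and we must prove
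the conclusion when $R$ exceeds a universal polynomial in $K$.

We use parameters $D,D',M,R$, chosen in this order, each one exceeding a
sufficiently large polynomial in $K$ and its predecessors. Put
$J=\lceil N^M\rceil$. A constant written $O(1)$ is independent of these
parameters. We shall apply $f$ and $\bar f$ only within distance $O_M(1)$ of
the base points, so the estimates of the next subsection will always be
available.

\subsection{Coordinates on a ball of $G$}

Write $|g|=d(1,g)$ and $B(r)=\{g:|g|\le r\}$. Write $v(g)$, $x(g)$, $h(g)$ and
$d_T(g,g')$ for the values of these functions at $f(g)$, $f(g')$. On a ball
$B(R/A)$ with $A=O(1)$ we have $d(g,g')\le Kd(fg,fg')+3$, and
\begin{equation}\label{e:invariance}
h(gu)=h(g)+h(u)+O(1),\qquad d_T(gu,gu')=d_T(u,u')+O(1).
\end{equation}
To prove \eqref{e:invariance}, apply Proposition \ref{p:local} to
$\phi(p)=f(g\bar f(p))$ and $\psi(p)=f(g^{-1}\bar f(p))$, with base points
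$o$ and $f(g)$. After $\psi$ is redefined at its base point, these maps form a
local $(O(1),O(1))$-quasi-isometry of radius $R/(10K^2)$.

The next lemma is immediate from \eqref{e:tree}--\eqref{e:upper}.

\begin{lemma}[chains]\label{l:chains}
Let $1=g_0,\ldots,g_k$ satisfy $d(g_i,g_{i+1})\le r$ and $h(g_i)\ge-r$ for all
$i$. If $h(g_k)\le r$, then $d_T(1,g_k)=O_r(1)$. If $h(g_i)\le r$ for all $i$,
then also
$$|x(g_k)|\le kN^{O_r(1)},\qquad |g_k|\le O_r(1)+2K\log_N(1+k).$$
\end{lemma}

Put $\delta=3K+3$. By \eqref{e:cover}, the ball $B(r)$ has a partition into at
most $N^{O_r(1)}$ \emph{cells} of diameter $\le\delta$. The \emph{type} of a
tuple $(g_0,\ldots,g_l)$ of diameter $\le r$, where $l\le3$, is the list of the
cells containing the elements $g_0^{-1}g_i$. There are at most $N^{O_r(1)}$
types. If $(g_i)$ and $(g_i')$ have the same type, then left multiplication by
$g_0'g_0^{-1}$ takes each $g_i$ to within $\delta$ of $g_i'$. Counting types,
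rather than elements, is what makes Theorem A uniform in the generating set.

\subsection{Forks}

In \cite{FM2} a branch point of the tree is specified by two points of the
upper boundary. We use a finite version of this device. Put
\begin{align*}
\depth(g,g')&=\min\{h(g),h(g')\}-h\bigl(v(g)\wedge v(g')\bigr)\\
&=\tfrac12\bigl(d_T(g,g')-|h(g)-h(g')|\bigr).
\end{align*}
By \eqref{e:invariance} there is $e_0=O(1)$ with
$|\depth(g,gu)-\depth(1,u)|\le e_0$. Let $A_1=K\delta+2+e_0$ and
$A_2=2K(A_1+e_0+1)+1$.

\begin{Definition}[fork]
A \emph{fork} is a pair $(g,gu)$, where $g$ is any element of $G$,
$|u|\le A_2$, and $\depth(1,u)\ge A_1$. Two forks are \emph{adjacent} if their
first entries are within $\delta$ of each other, and so are their second
entries. This defines a graph $\F$, on which $G$ acts by left multiplication.
Let $\rho$ be its graph metric, with values in $\Z\cup\{\infty\}$.
\end{Definition}

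The coordinates of a fork are those of its first entry. Choose
$v_1,v_2\in T_n$ at height $A_1+e_0+1$ with $v_1\wedge v_2=v_0$. The pairs
$$\tau_j=\bigl(\bar f(v_1,j),\bar f(v_2,j)\bigr),\qquad j\in\Z,\ |j|\le J^5,$$
are forks, $\rho(\tau_j,\tau_{j+1})\le1$, and $|x(\tau_j)-j|\le N^{O(1)}$. Put
$\tau=\tau_0$.

\begin{lemma}\label{l:confined}
If $\alpha=(g,g')$ is a fork with $\rho(\tau,\alpha)=k\le J^5$, then
$v(g)\wedge v(g')=v_0$, $d_T(1,g)=O(1)$, and $|g|\le O(1)+2K\log_N(2+k)$.
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being clear. If the assertions hold
for a fork, then the entries of its neighbors have length $O_M(1)$, so they
have coordinates. The fork has depth at least $K\delta+2$, and passing to a
neighbor moves each entry by at most $K\delta+1$ in the tree. Hence the branch
point $v(g)\wedge v(g')$ does not move at all. Since $d(g,g')\le A_2$, the
second assertion follows. The third follows from Lemma \ref{l:chains}.
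\end{proof}

Let $Y$ be the ball of radius $J^4$ around $\tau$ in $\F$. For $\alpha\in Y$
put $\lambda(\alpha)=\pm\rho(\tau,\alpha)$, with the sign $+$ exactly when
$x(\alpha)\ge x(\tau)$.

\begin{proposition}[$Y$ is roughly an interval]\label{p:line}
There is an integer $L$, $1\le L\le N^{O(1)}$, such that for all
$\alpha,\beta\in Y$,
\begin{gather*}
|x(\alpha)-x(\beta)|/L\le\rho(\alpha,\beta)\le|x(\alpha)-x(\beta)|+L,\\
\bigl|\,\rho(\alpha,\beta)-|\lambda(\alpha)-\lambda(\beta)|\,\bigr|\le L.
\end{gather*}
\end{proposition}

\begin{proof}
By Lemma \ref{l:confined} there is $\theta\le N^{O(1)}$ such that $x$ changes
by at most $\theta$ along each edge within $J^5$ of $\tau$. This gives the
first inequality. We may assume $|x(\tau_j)-j|\le\theta-1$.

We claim there is $L_0\le N^{O(1)}$ such that, if $\alpha,\beta$ are within
$J^5/3$ of $\tau$ and $|x(\alpha)-x(\beta)|\le\theta$, then
$\rho(\alpha,\beta)\le L_0$. The proof uses the classical argument on
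horizontal chords (compare \cite{Hopf}). Let $\alpha_0,\ldots,\alpha_k$ be a
geodesic from $\alpha$ to $\beta$, and read indices modulo $k+1$. Fix
$1\le l\le k$. As $i$ runs around the cycle, the numbers
$x(\alpha_{i+l})-x(\alpha_i)$ have sum zero and change by at most $2\theta$ at
each step. So one of them has absolute value at most $\theta$. By
\eqref{e:upper}, the four entries of the corresponding forks
$\alpha_i,\alpha_{i+l}$ form a set of diameter $O(1)$ in $G$, and the distance
between these forks is $l$ or $k+1-l$. Thus at least $k/2$ different values of
$\rho$ occur among pairs of forks of diameter $O(1)$. For pairs of the same
type, the values of $\rho$ differ by at most $2$. Hence $k\le N^{O(1)}$, which
proves the claim.

By the claim each $\alpha\in Y$ is within $L_0$ of
$\tau_{\lfloor x(\alpha)\rfloor}$, and the second inequality follows. Finally,
let $\alpha,\beta,\gamma\in Y$, with $x(\beta)$ between $x(\alpha)$ and
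$x(\gamma)$. By the claim a geodesic from $\alpha$ to $\gamma$ passes within
$L_0$ of $\beta$, so
$$0\le\rho(\alpha,\beta)+\rho(\beta,\gamma)-\rho(\alpha,\gamma)\le2L_0.$$
Applied to triples containing $\tau$, this gives the assertion about
$\lambda$.
\end{proof}

\subsection{A translation along the horocycle}

For $b\in G$ put $\|b\|=\rho(\tau,b\tau)$. This function is symmetric and
subadditive. By Lemma \ref{l:confined}, Proposition \ref{p:line} and
\eqref{e:lower}, if $\|b\|\le J^4$ then
\begin{equation}\label{e:norm}
d_T(1,b)=O(1),\quad |b|\le O(1)+2K\log_N(2+\|b\|),\quad
\|b\|\le N^{O(1+|b|)}.
\end{equation}

\begin{lemma}[repetition]\label{l:repeat}
For each $r$ there is an integer $N_r\le N^{O_r(1)}$ with the following
property. If $g_0,\ldots,g_{N_r}$ satisfy $d_T(1,g_i)\le r$ and
$|x(g_i)|\le J^2$, then for some $i<i'$,
$$\|g_{i'}g_i^{-1}\|\le|x(g_i)|+|x(g_{i'})|+3.$$
\end{lemma}

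\begin{proof}
Let $j(i)=\lfloor x(g_i)\rfloor$. The element $g_i$ and the two entries of
$\tau_{j(i)}$ form a triple of diameter $O_r(1)$. If two of these triples have
the same type, then $\rho(g_{i'}g_i^{-1}\tau_{j(i)},\tau_{j(i')})\le1$. Now use
$\rho(\tau,\tau_j)\le|j|$.
\end{proof}

\begin{lemma}[translation length]\label{l:translation}
If $\|b\|\le J$, there is $\ell(b)\in[0,\|b\|]$ such that
$$\bigl|\,\|b^k\|-\ell(b)|k|\,\bigr|\le15(L+\|b\|)\qquad\text{for }|k|\le J^2.$$
\end{lemma}

\begin{proof}
Put $e=L+\|b\|$ and $\lambda_k=\lambda(b^k\tau)$ for $0\le k\le J^2$. Fix $l$.
By Proposition \ref{p:line}, the numbers $\lambda_{k+l}-\lambda_k$ change by at
most $2e$ when $k$ increases by $1$, and their absolute values are within $L$
of $\|b^l\|=|\lambda_l|$. If $\|b^l\|>2e$ they all have the same sign. So in
any case $|\lambda_{k+l}-\lambda_k-\lambda_l|\le5e$.

The same inequality holds for $\nu_k=\lambda_k-k\lambda_{J^2}/J^2$, and
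$\nu_{J^2}=0$. Let $|\nu_k|$ attain its maximum $\nu$ at $k$. Then
$k'=\min(k,J^2-k)$ satisfies $|\nu_{k'}|\ge\nu-5e$, and so
$\nu\ge|\nu_{2k'}|\ge2\nu-15e$. Take $\ell(b)=|\lambda_{J^2}|/J^2$.
\end{proof}

\begin{proposition}\label{p:a}
There is $a\in G$ with $|a|=O(1)$, $\|a\|\le N^{O(1)}$ and $\ell(a)\ge1/2$,
having the following property. If $d_T(1,g)\le r$ and $|x(g)|\le J^2/2$, then
$d(a^j,g)=O_r(1)$ for some $j$ with $|j|\le|x(g)|+N^{O(1)}$.
\end{proposition}

\begin{proof}
Since $\rho(\tau,\tau_{J^2})\ge J$, there is a geodesic of length $J$ starting
at $\tau$. Mark off consecutive segments of length $4L$ on it. The two ends of
each segment form a pair of forks of diameter $O(1)$ in $G$. Among the first
$N^{O(1)}$ segments, two have ends of the same type, say $[\alpha,\beta]$ and a
later one $[\alpha',\beta']$. So there is $a\in G$ with
$\rho(a\alpha,\alpha')\le1$ and $\rho(a\beta,\beta')\le1$. Clearly
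$\|a\|\le N^{O(1)}$, and then $|a|=O(1)$ by \eqref{e:norm}.

Let $e=\rho(\alpha,\alpha')\ge4L$. We have $\rho(\alpha,a\beta)\ge e+4L-1$ and
$\rho(a^2\alpha,a\beta)=\rho(a\alpha,\beta)\le e-4L+1$. Hence
$\rho(\alpha,a^2\alpha)\ge6L$, and so $\rho(\alpha,a\alpha)\ge3L$. Consider the
sequence $\lambda(a^k\alpha)$, $|k|\le J^2$. The absolute values of its
increments are within $L$ of $\rho(\alpha,a\alpha)$. If two consecutive
increments had opposite signs, we would get $\rho(\alpha,a^2\alpha)\le3L$. So
the sequence is monotone, with increments of size at least $2$. It follows
that $\ell(a)\ge1/2$.

It also follows, by Proposition \ref{p:line}, that once $k$ exceeds a bound
$N^{O(1)}$ the numbers $x(a^k\alpha)$ and $x(a^{-k}\alpha)$ have opposite signs
and absolute values at least $k-N^{O(1)}$. The sequence $x(a^j\alpha)$ has
steps at most $N^{O(1)}$. So it comes within $N^{O(1)}$ of $x(g)$ for some
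$|j|\le|x(g)|+N^{O(1)}$. The entries of $a^j\alpha$ are within $O(1)$ of $a^j$,
and \eqref{e:upper} finishes the proof.
\end{proof}

\section{An exact height function}
\label{s:height}

The error in the first formula of \eqref{e:invariance} may accumulate along a
path. The purpose of this section is to remove it.

\begin{proposition}\label{p:chi}
There is a function $\chi\colon B(D)\to\R$ such that:
\begin{itemize}
\item $\chi(gg')=\chi(g)+\chi(g')$ whenever $g,g',gg'\in B(D)$;
\item $\chi(g)=h(g)+O(1)$;
\item $\chi(b)=0$ if $\|b\|\le J^4$.
\end{itemize}
\end{proposition}

It matters that the constant in the second item is independent of $D$. We
first make the error exponentially small, and then round it to zero. In this
section $Q$ stands for various positive quantities bounded by $N^{O_{D'}(1)}$,
and $y=y'\pm Q$ means $|y-y'|\le Q$. Since $M$ is chosen after $D'$, we may
assume that $J$ exceeds any fixed power of each of them.

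\subsection{Stretch factors}

\begin{lemma}\label{l:stretch}
There are $r=O_{D'}(1)$ and, for each $g\in B(D')$, a number $\mu(g)\in[0,Q]$
such that:
\begin{enumerate}
\item if $|k|\le J^{3/2}$, then $d(a^j,ga^k)\le r$ for some $j$ with
$|j|\le|k|N^{h(g)+O(1)}+Q$;
\item if $|j|,|k|\le J^2$ and $d(a^j,ga^k)\le2r$, then $|j|=\mu(g)|k|\pm Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:norm} and \eqref{e:invariance} we have $d_T(g,ga^k)=O(1)$. Since
$|a|=O(1)$, it follows from \eqref{e:lower} that
$|x(ga^k)|\le|k|N^{h(g)+O(1)}+Q$. Now (1) follows from Proposition \ref{p:a}.

Applying Lemma \ref{l:repeat} to $g,ga,ga^2,\ldots$ we find $p$ with
$1\le p\le Q$ such that $b=ga^pg^{-1}$ satisfies $\|b\|\le Q$. Given $j,k$ as
in (2), write $k=pl+k_0$ with $|k_0|<p$ and $|l|\le|k|$. Then
$ga^k=b^lga^{k_0}$, and $|ga^{k_0}|=O_{D'}(1)$ by \eqref{e:norm}. Thus
$|a^{-j}b^l|=O_{D'}(1)$. Also $\|a^{-j}b^l\|\le J^4$, so \eqref{e:norm} improves
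this to $\|a^{-j}b^l\|\le Q$. Hence $\|a^j\|=\|b^l\|\pm Q$, and Lemma
\ref{l:translation} gives $\ell(a)|j|=\ell(b)|l|\pm Q$. Take
$\mu(g)=\ell(b)/(p\,\ell(a))$.
\end{proof}

\begin{lemma}\label{l:almost}
The function $\chi_0=\log_N\mu$ is defined on $B(D')$. It satisfies
$\chi_0=h+O(1)$, and it has the other two properties of Proposition
\ref{p:chi} on $B(D')$, up to errors of at most $Q/J$.
\end{lemma}

\begin{proof}
Let $g,g',gg'\in B(D')$. Using Lemma \ref{l:stretch}(1) twice, choose $k,j$
with $d(a^k,g'a^J)\le r$ and $d(a^j,ga^k)\le r$. Then
$d(a^j,gg'a^J)\le2r$. Three applications of (2) give
$$\mu(gg')=\mu(g)\mu(g')\pm Q/J.$$

Next let $b\in B(D')$ with $\|b\|\le J^4$, so that $\|b\|\le Q$. Choose $j$ by
(1) with $d(a^j,ba^J)\le r$. By \eqref{e:norm} we have $\|a^{-j}ba^J\|\le Q$, so
$\|a^j\|=\|a^J\|\pm Q$, and so $|j|=J\pm Q$. Therefore $\mu(b)=1\pm Q/J$.

This applies in particular to $b=1$. Hence $\mu(g)\mu(g^{-1})\ge1/2$ and
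$\mu(g)\ge1/Q$ for all $g\in B(D')$, and we may take logarithms in the two
estimates. Finally, (1) and (2) with $k=J$ give $\mu(g)\le N^{h(g)+O(1)}$. The
same bound for $g^{-1}$ gives $\mu(g)\ge N^{h(g)-O(1)}$.
\end{proof}

\subsection{Proof of Proposition \ref{p:chi}}
\label{ss:rounding}

Choose $t_0\in G$ with $|t_0|=O(1)$ and $c_0:=\chi_0(t_0)\ge1$. The image under
$\bar f$ of a suitable point above $o$ will do. Let $\sigma\in B(D)$. We show
that $\chi_0(\sigma)/c_0$ is very close to a rational number with small
denominator.

Let $q_i=\lfloor i\chi_0(\sigma)/c_0\rfloor$, and define
$$g_0=1,\qquad g_{i+1}=g_i\,\sigma\,t_0^{\,q_i-q_{i+1}}.$$
Each step multiplies by $O_D(1)$ elements of $B(D)$. As long as the preceding
terms lie in $B(D'/2)$, Lemma \ref{l:almost} gives
\begin{equation}\label{e:drift}
\chi_0(g_i)=i\chi_0(\sigma)-q_ic_0\pm(i+1)Q/J.
\end{equation}
While the error is at most $1$, the heights $h(g_i)$ are therefore $O(1)$.
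Lemma \ref{l:chains} then gives
$$d_T(1,g_i)\le r,\qquad|x(g_i)|\le iN^{O_D(1)},\qquad
|g_i|\le O_D(1)+2K\log_N(1+i),$$
for some $r=O_D(1)$. The number $N_r$ of Lemma \ref{l:repeat} is at most
$N^{O_D(1)}$. As $D'$ and $M$ are large, induction shows that
$g_i\in B(D'/2)$, and that all these estimates hold, for $i\le N_r$.

Lemma \ref{l:repeat} now gives $i<i'\le N_r$ such that $b=g_{i'}g_i^{-1}$
satisfies $\|b\|\le J$. Put $p=i'-i$ and $q=q_{i'}-q_i$. By Lemma
\ref{l:almost} and \eqref{e:drift},
$$|p\chi_0(\sigma)-qc_0|\le Q/J,\qquad1\le p\le N_r.$$
Define $\chi(\sigma)=c_0q/p$, so that $|\chi-\chi_0|\le Q/J$ on $B(D)$. The
second property in Proposition \ref{p:chi} follows. The errors in the first
and third properties are at most $Q/J<N_r^{-3}$, and each is $c_0$ times a
rational number with denominator at most $N_r^3$. So they vanish. \qed

\section{Finishing the proof of Theorem A}
\label{s:proof}

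Let $\Sigma=B(A)$, where $A=O(1)$ is so large that $A\ge\delta$, that
$a\in\Sigma$, and that $c:=\max_\Sigma\chi\ge1$. Note that $c=O(1)$. Choose
$t\in\Sigma$ with $\chi(t)=c$.

For $g\in B(D)$ put $\hat g=(g,\chi(g))\in G\times\R$. Let $\hat G$ be the
group generated by the finite set $\{\hat\sigma:\sigma\in\Sigma\}$. It maps onto
$G$, and the second coordinate is a homomorphism $\hat G\to\R$, which we also
call $\chi$. A \emph{path} means a path in the Cayley graph of $G$ or $\hat G$
for these generators. By Proposition \ref{p:chi}, a path $1=g_0,g_1,\ldots$ which
stays in $B(D)$ lifts to the path $\hat g_0,\hat g_1,\ldots$

Let $H$ be the set of elements of $\ker\chi$ which are joined to $1$ by a path
on which $\chi\ge0$. This is a subgroup of $\hat G$ containing $\hat a$, and
\begin{equation}\label{e:ascending}
\hat tH\hat t^{-1}\subset H,\qquad
\ker\chi=\bigcup_{i\ge0}\hat t^{-i}H\hat t^{\,i}.
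\end{equation}
We shall prove that $H$ is virtually cyclic.

\paragraph*{Step 1: Conjugates of the generators.}
We claim there is $c_1=O(1)$, independent of $k\ge1$, such that if $D$ is large
compared with $k$, then each $\hat t^k\hat\sigma\hat t^{-k}$, $\sigma\in\Sigma$, is
joined to $1$ by a path on which $|\chi|\le c_1$.

Let $g=t^k\sigma t^{-k}$. The path spelled by this word has $\chi\ge-c$, and
$|\chi(g)|\le c$. By Lemma \ref{l:chains} we get $d_T(1,g)=O(1)$, independently of
$k$. Cut the horocyclic arc from $o$ to $(v_0,x(g))$ into arcs of length $\le1$,
and apply $\bar f$ to their endpoints. This gives a path in $B(O(k))$, with
$|h|\le1$, which ends within $O(1)$ of $g$. Complete it by a geodesic to $g$.
The lift of the resulting path proves the claim.

Fix $k=\lceil c_1\rceil+1$, so that $kc\ge c_1+c$, and put $c_2=(k+2)c+c_1=O(1)$.
Let $W$ be the component of $1$ in the subgraph spanned by
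$\chi^{-1}[0,c_2]\subset\hat G$.

\paragraph*{Step 2: $H\subset W$.}
We lower the peaks of a path, as in the theory of Bieri, Neumann and Strebel
\cite{BNS}. Take a path with $\chi\ge0$ from $1$ to an element of $H$, and
suppose that the maximum $y$ of $\chi$ on it exceeds $c_2$. Consider an
excursion $w_0,\ldots,w_l$ above the level $y-c$, so that $\chi>y-c$ at the
interior vertices and $y-2c<\chi\le y-c$ at the two ends. Replace it as
follows. Descend from $w_0$ to $w_0\hat t^{-k}$, join each $w_i\hat t^{-k}$ to
$w_{i+1}\hat t^{-k}$ by a translate of a path from Step~1, and ascend from
$w_l\hat t^{-k}$ to $w_l$. On the new piece we have
$$0\le y-2c-kc-c_1\le\chi\le y-c.$$
Doing this for every excursion lowers the maximum by at least $c$. After
finitely many rounds the path lies in $W$.

\paragraph*{Step 3: $W$ is a finite union of cosets $\langle\hat a\rangle w$.}
The group $\langle\hat a\rangle$ acts on the locally finite graph $W$. So it is
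enough to bound the length of a geodesic $1=w_0,w_1,\ldots$ in $W$ such that
each $w_i$ is at distance exactly $i$ from $\langle\hat a\rangle$ in $W$.

Let $g_i\in G$ be the image of $w_i$. As long as these images stay in $B(D)$,
we have $w_i=\hat g_i$ and $h(g_i)=O(1)$. Lemma \ref{l:chains} then gives
$$d_T(1,g_i)=O(1),\quad|x(g_i)|\le iN^{O(1)},\quad
|g_i|\le O(1)+2K\log_N(1+i).$$
If also $i\le J$, Proposition \ref{p:a} gives $g_i=a^{j(i)}u_i$ with
$|j(i)|\le J^2$ and $u_i\in B(r)$, for some $r=O(1)$. Let $N'\le N^{O(1)}$ be the
number of cells of $B(r)$. None of these bounds depends on $D$. So, for large
$D$, induction shows that $g_i$ and $a^{j(i)}$ lie in $B(D)$ for all $i\le2N'$.
Since $\chi(a^{j(i)})=0$, we get $w_i=\hat a^{j(i)}\hat u_i$. Thus $\hat u_i$ lies in
$W$, at distance $i$ from $\langle\hat a\rangle$.

If the geodesic had length $2N'$, two of $u_0,u_2,\ldots,u_{2N'}$ would lie in
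the same cell. Their lifts would be equal or adjacent in $W$, although their
distances from $\langle\hat a\rangle$ differ by at least $2$. This is absurd.

\paragraph*{Step 4: A Baumslag-Solitar subgroup.}
By Steps 2 and 3, the group $H$ is virtually cyclic and $\chi(W)$ is finite.
Given any word in the generators of $\hat G$, put $\hat t$ in front of it, and
after each letter insert $\hat t$, $\hat t^{-1}$ or nothing, so as to bring $\chi$
back into $[c,2c)$. The new word spells a path in $W$. Hence $\chi(W)$ meets
every class of $\chi(\hat G)/c\Z$. It follows that
$\ker\chi\rtimes\langle\hat t\rangle$ has finite index in $\hat G$.

If $H$ is finite, then $\ker\chi=H$ by \eqref{e:ascending}, and $G$ is virtually
cyclic. Otherwise let $e$ be the index of an infinite cyclic normal subgroup of
$H$. The $e$th powers in $H$ generate an infinite cyclic group
$\langle z\rangle$ of finite index, and $\hat tz\hat t^{-1}=z^l$ for some $l\ne0$.
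By \eqref{e:ascending}, the union of the groups
$\hat t^{-i}\langle z\rangle\hat t^{\,i}$ has index at most $[H:\langle z\rangle]$ in
$\ker\chi$. So $\langle z,\hat t^{\,2}\rangle$ has finite index in $\hat G$.
Therefore $G$ has a finite index subgroup which is a quotient of $\BS(1,m)$,
where $m=l^2$.

Suppose $m\ge2$. In $\BS(1,m)=\Z[1/m]\rtimes\Z$ the subgroup $\Z[1/m]$ is its own
centralizer. A nontrivial normal subgroup therefore meets it in a nonzero
ideal, which has finite index in $\Z[1/m]$. So the proper quotients of
$\BS(1,m)$ are virtually cyclic, and we are done. If $m=1$, then $G$ is
virtually cyclic or virtually $\Z^2$.

\paragraph*{Step 5: $G$ is not virtually $\Z^2$.}
Suppose it is, and let $G_0$ be the centralizer of a normal subgroup $\Z^2$ of
finite index. Then $G/G_0$ is a finite subgroup of $\GL(2,\Z)$, so it has order
at most $12$. The transfer gives a homomorphism $\pi\colon G_0\to\R^2$ whose
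image spans. Put $\Sigma_0=G_0\cap B(25)$. Using coset representatives of
length at most $11$, we can write each $g\in G_0$ as a product of $O(1+|g|)$
elements of $\Sigma_0$. Give $\R^2$ the norm whose unit ball is the convex hull
of $\pi(\Sigma_0)$. Then $\pi(g)$ has norm $O(1+|g|)$.

In \S\ref{ss:rounding} we may take $t_0\in G_0$, by passing to a bounded power.
For each $\sigma\in\Sigma_0$ that argument gives $b\in G_0$ with $\|b\|\le J$ and
$\pi(b)=p\pi(\sigma)-q\pi(t_0)$, where $p\ge1$. By \eqref{e:norm} we have
$|b^J|=O(M)$, so $\pi(b)$ has norm at most $O(M)/J<1/2$. Hence $\pi(\Sigma_0)$, and
with it the whole unit ball, lies within $1/2$ of the proper subspace
$\R\,\pi(t_0)$. This is impossible, and Theorem A is proved. \qed

\section{The logarithmic threshold}
\label{s:log}

We return to the unscaled metrics. In the next two subsections constants may
depend on $m$, $n$ and $K$.

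\subsection{A logarithmic error is necessary}

The following is a quantitative form of Cooper's measure linearity argument
in the appendix to \cite{FM1}.

\begin{proposition}\label{p:lowerlog}
Suppose that $m,n\ge2$ are not powers of a common integer. If there is a local
$(K,C)$-quasi-isometry of radius $R\ge1$ between $X_m$ and $X_n$, then
$\log R=O(C+1)$.
\end{proposition}

\begin{proof}
Call the maps $\phi,\psi$, and put $F(v)=v(\phi(v,0))$ and
$\bar F(w)=v(\psi(w,0))$. Apply Proposition \ref{p:local} with
$s=\max(C,1,\log m,\log n)$. It gives $R_1\asymp R$ and $\Delta=O(C+1)$, with
$\Delta\ge s$, such that on the $R_1$-balls of the two trees, $F$ and $\bar F$
preserve heights and distances up to $\Delta$, and $\bar FF$ moves points by at
most $\Delta$. By \eqref{e:tree},
\begin{equation}\label{e:meet}
|h(\bar Fw\wedge\bar Fw')-h(w\wedge w')|\le2\Delta .
\end{equation}
Let $l=\lfloor R_1/(5\log n)\rfloor$ and $y=l\log n$. We may assume that
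$y\ge20\Delta$. Let $k_1=\lfloor y/(2\log m)\rfloor\asymp R$.

Let $v\in T_m$ be a vertex which is $k\le k_1$ levels above the base vertex. Let
$S(v)$ be the set of vertices $w$ of height $y$ in the $R_1$-ball of $T_n$ such
that $\bar Fw$ is above $v$. For $k<k_1$, the sets belonging to the $m$ children
of $v$ partition $S(v)$. The set $S(v)$ is nonempty: take $v'$ above $v$ at height
$y$, and $w$ at height $y$ within $\Delta$ of $Fv'$. Then
$d(\bar Fw,v')\le3\Delta$.

By \eqref{e:meet}, all of $S(v)$ lies above one point of height $h(v)-2\Delta$.
Conversely, let $w\in S(v)$, and let $w'$ be a vertex of height $y$ with
$h(w\wedge w')\ge h(v)+2\Delta$. Then $w'$ is within $3y+2\Delta\le R_1$ of the base
vertex, and $w'\in S(v)$ by \eqref{e:meet}. Put
$l(k)=\lceil(k\log m+2\Delta)/\log n\rceil$ and $B=ne^{4\Delta}$. We have shown that
$$\#S(v)=a_v\,n^{l-l(k)}\qquad\text{for an integer }1\le a_v\le B.$$

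Now let $v_0,v_1,\ldots,v_{k_1}$ be a uniformly random ascending path from the
base vertex. Then
$$Z_k=m^kn^{-l}\,\#S(v_k)=a_{v_k}m^kn^{-l(k)}$$
is a martingale with values in $[1/B,B]$. By the hypothesis on $m,n$, some
integer combination $\omega$ of two $p$-adic valuations satisfies
$\omega(n)=0\ne\omega(m)$. Since $\omega(Z_k)=k\,\omega(m)+O(\log B)$, there is a positive
integer $j=O(\Delta)$ such that $Z_{k+j}\ne Z_k$ whenever $k+j\le k_1$, on every
path. The ratio $Z_{k+j}/Z_k$ is a rational number with denominator at most
$Bnm^j$. Hence $|Z_{k+j}-Z_k|\ge(B^2nm^j)^{-1}$. Martingale increments are
orthogonal, so
$$\lfloor k_1/j\rfloor\,(B^2nm^j)^{-2}\le\mathbf E\,Z_{k_1}^2\le B^2.$$
Therefore $\log k_1=O(\Delta)$.
\end{proof}

\subsection{A logarithmic error is sufficient}

Xi \cite{Xi} showed that dust-like self-similar Cantor sets of equal dimension
admit bijections which asymptotically preserve the logarithm of distance. We
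need such a bijection, with a rate, between the upper boundaries of $T_m$ and
$T_n$. We build it by sharing out branches as evenly as possible, as in
\cite{Nairne}, but alternating between the two trees.

\begin{proposition}\label{p:upperlog}
For all $m,n\ge2$, the spaces $X_m$ and $X_n$ are $O(\log)$-equivalent.
\end{proposition}

\begin{proof}
For a point $v$ of either tree, let $|v|$ be its distance from the base vertex.
The \emph{clone} $[v]$, of height $h(v)$, is the set of ends above $v$. Give the
set of upward ends the measure for which $[v]$ has mass $e^{-h(v)}$ when $v$ is a
vertex.

\paragraph*{Step 1: A bijection of ends.}
On the descending rays from the base vertices, let $v_i\in T_m$ and $w_i\in T_n$
be vertices nearest to height $-2i\log(mn)$, for $i\ge0$. Put $U_0=[v_0]$ and
$U_i=[v_i]-[v_{i-1}]$, and define $V_i$ likewise in $T_n$. The sets $U_i,V_i$ have
comparable measures, and each is a nonempty union of boundedly many clones of
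equal height.

A \emph{matched pair} $(U,V)$ consists of a union $U$ of $p$ clones of equal
height in one tree, and a finite union $V$ of clones of equal height in the
other. To \emph{refine it at stage $k$}, cut $V$ into at least $pk^2$ clones of
equal height, going up as few levels as possible. Share these out among the
$p$ clones of $U$, as evenly as possible. This produces $p$ new matched pairs,
in each of which the share is listed first and the single clone second.

Start with the pairs $(U_i,V_i)$, and refine all pairs at the stages
$k=2,3,\ldots$ A share at stage $k$ consists of between $k^2$ and $O(k^2)$ clones.
Its measure is $1/p$ times that of $V$, up to a factor in $[1-k^{-2},1+k^{-2}]$.
As $\sum k^{-2}$ converges, the two sides of every pair have comparable measures.

Given an end $\xi\in U_i$, let $P_k\ni\xi$ and $P'_k$ be the two sides of its pair
after stage $k$, and let $e^{-y_k}$ be the measure of $P_k$. There is a constant
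$A$ such that:
\begin{itemize}
\item $y_2=h(v_i)+O(1)$, and $1\le y_{k+1}-y_k\le A\log k$;
\item each of $P_k,P'_k$ is a union of clones of height at most $y_k+A\log k$, and
lies in a clone of height at least $y_k-A\log k$.
\end{itemize}
For the last assertion, note that a share lies in the single clone of the
previous stage, or in $[w_i]$ when $k=2$. So the nested sets $P_k$ and $P_k'$
shrink to points, and $\Phi(\xi)=\bigcap_kP'_k$ defines a bijection between the
sets of upward ends. It satisfies $\Phi(P_k)=P'_k$ and $\Phi[v_i]=[w_i]$.

\paragraph*{Step 2: Images of clones.}
We claim that for every $v\in T_m$,
\begin{equation}\label{e:clone}
\Phi[v]\text{ lies in a clone of height }h(v)-O(\log(2+|v|)).
\end{equation}
Take $\xi\in[v]$, say $\xi\in U_i$. If $h(v)<y_2+A\log2$, then $[v]\subset[v_{i'}]$
for some $i'\ge i$ with $h(v_{i'})=h(v)-O(1)$, and the claim is clear. Otherwise
let $k$ be the largest integer with $y_k+A\log k\le h(v)$. Then $[v]\subset P_k$,
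so $\Phi[v]$ lies in a clone of height $h(v)-O(\log k)$. Moreover
$k\le h(v)-h(v_i)+O(1)\le|v|+O(1)$, because for $i\ge1$ the segment $[v_0,v]$ passes
through $v_{i-1}$. This proves \eqref{e:clone}. The same proof applies to
$\Phi^{-1}$.

\paragraph*{Step 3: The maps.}
Let $F(v)$ be the point of height $h(v)$ below some end in $\Phi[v]$, and define
$\bar F$ similarly from $\Phi^{-1}$. These maps preserve the base vertices.
Applying \eqref{e:clone} to $v\wedge v'$, and using \eqref{e:tree}, we get
$d(Fv,Fv')\le d(v,v')+O(\log R)$ for $|v|,|v'|\le R$ and $R\ge2$. The set
$\Phi^{-1}[Fv]$ contains an end above $v$ and an end above $\bar FFv$, so
\eqref{e:clone} for $\Phi^{-1}$ gives $d(\bar FFv,v)=O(\log R)$. The symmetric
statements hold as well.

Define $f(v,x)=(Fv,x)$ and $\bar f(w,x)=(\bar Fw,x)$. These maps commute with the
projections $p\mapsto(x(p),e^{h(p)})$ to $\hyp^2$. If $d_{\hyp}$ denotes distance
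between projections, then $\max(d_{\hyp},d_T)\le d\le d_{\hyp}+2d_T$ in both spaces.
So $(f,\bar f)$ restricts to a local $(3,O(\log R))$-quasi-isometry of radius $R$,
for every $R\ge2$.
\end{proof}

\subsection{Proofs of Theorem B and Corollary C}

Suppose first that $G$ is virtually $\BS(1,m)$, so that $G$ is quasi-isometric to
$X_m$. If $m,n$ are powers of a common integer, then $\BS(1,m)$ and $\BS(1,n)$ are
abstractly commensurable, and (1) holds. Otherwise (2) follows from
Propositions \ref{p:lowerlog} and \ref{p:upperlog}, since composing with a fixed
quasi-isometry changes $K$, $C+1$ and a large radius $R$ only by bounded factors.

Now suppose that $G$ is not virtually any $\BS(1,m)$. If $G$ is not virtually
cyclic, Theorem A gives $E_K(R)\ge(2K)^{-\kappa}R-\log n$, and (3) follows. If $G$ is
virtually cyclic, put $r=R/(2K)$. The ball $B(o,r)\subset X_n$ contains at least
$e^{r/2}/n$ points at mutual distance $\ge r$. If $C<r/2$, then $\bar f$ maps them
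injectively into the $R$-ball of $G$. For large $R$ this contradicts the linear
bound on the growth of $G$. So $E_K(R)\ge R/(4K)$, and (3) holds again. This
proves Theorem B.

If $G$ is $O(u)$-equivalent to $\BS(1,n)$, then $E_K(R)=O(u(R))$ for all large $K$.
This excludes case (3), and it excludes case (2) when $\liminf u(r)/\log r=0$.
Conversely, by Proposition \ref{p:upperlog} every group which is virtually
$\BS(1,m)$ is $O(\log)$-equivalent to $\BS(1,n)$. It is therefore $O(u)$-equivalent
to $\BS(1,n)$ whenever $\liminf u(r)/\log r>0$. The groups in case (2) are not
commensurable to $\BS(1,n)$, since their $E_K$ is unbounded. This proves
Corollary C. \qed

\section{Final comments: asymptotic cones}
\label{s:comments}

Local $(K,C_i)$-quasi-isometries of radii $R_i\to\infty$, with $C_i/R_i\to0$, induce
bilipschitz homeomorphisms between suitable asymptotic cones. One might hope
to assume in Theorem A only that such a homeomorphism exists. That is not
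enough: the lamplighter groups and the lattices in Sol have asymptotic cones
bilipschitz equivalent to those of $\BS(1,n)$ \cite[\S9]{CornulierCones}. The
exponentially long horocyclic arcs on which our proof rests do not converge
to arcs in the cone.

The proof gives an effective value of $\kappa$, which we have not tried to
optimize. We do not know whether Theorem A has an analogue for all the finitely
presented abelian-by-cyclic groups studied in \cite{FM3}. Proposition
\ref{p:line} uses in an essential way that horocycles are one-dimensional.

\begin{thebibliography}{99}

\bibitem{BNS} R. Bieri, W. Neumann and R. Strebel, \emph{A geometric invariant of
discrete groups}, Invent. Math. 90 (1987), 451--477.

\bibitem{BGT} E. Breuillard, B. Green and T. Tao, \emph{The structure of
approximate groups}, Publ. Math. IH\'ES 116 (2012), 115--221.

\bibitem{CornulierCones} Y. Cornulier, \emph{Dimension of asymptotic cones of Lie
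groups}, J. Topol. 1 (2008), 342--361.

\bibitem{CornulierSBE} Y. Cornulier, \emph{On sublinear bilipschitz equivalence of
groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019); arXiv:1702.06618.

\bibitem{Dymarz} T. Dymarz, \emph{Envelopes of certain solvable groups}, Comment.
Math. Helv. 90 (2015), 195--224.

\bibitem{EFW} A. Eskin, D. Fisher and K. Whyte, \emph{Coarse differentiation of
quasi-isometries II: Rigidity for Sol and lamplighter groups}, Ann. of Math. 177
(2013), 869--910.

\bibitem{FM1} B. Farb and L. Mosher, \emph{A rigidity theorem for the solvable
Baumslag-Solitar groups}, with an appendix by D. Cooper, Invent. Math. 131 (1998),
419--451.

\bibitem{FM2} B. Farb and L. Mosher, \emph{Quasi-isometric rigidity for the
solvable Baumslag-Solitar groups, II}, Invent. Math. 137 (1999), 613--649.

\bibitem{FM3} B. Farb and L. Mosher, \emph{On the asymptotic geometry of
abelian-by-cyclic groups}, Acta Math. 184 (2000), 145--202.

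\bibitem{Gromov} M. Gromov, \emph{Groups of polynomial growth and expanding maps},
Publ. Math. IH\'ES 53 (1981), 53--73.

\bibitem{Hopf} H. Hopf, \emph{\"Uber die Sehnen ebener Kontinuen und die Schleifen
geschlossener Wege}, Comment. Math. Helv. 9 (1937), 303--319.

\bibitem{Nairne} P. Nairne, \emph{Embeddings of trees, Cantor sets and solvable
Baumslag-Solitar groups}, arXiv:2204.03983.

\bibitem{OpenAI} OpenAI, \emph{Quasi-isometric recognition of virtually polycyclic
groups}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{ShalomTao} Y. Shalom and T. Tao, \emph{A finitary version of Gromov's
polynomial growth theorem}, Geom. Funct. Anal. 20 (2010), 1502--1547.

\bibitem{Shchur} V. Shchur, \emph{On the quantitative quasi-isometry problem:
transport of Poincar\'e inequalities and different types of quasi-isometric
distortion growth}, arXiv:1401.7315.

\bibitem{TabackWhyte} J. Taback and K. Whyte, \emph{The large scale geometry of
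some metabelian groups}, arXiv:math/0301178.

\bibitem{WilkieDries} A. Wilkie and L. van den Dries, \emph{An effective bound for
groups of linear growth}, Arch. Math. 42 (1984), 391--396.

\bibitem{Xi} L.-F. Xi, \emph{Quasi-Lipschitz equivalence of fractals}, Israel J.
Math. 160 (2007), 1--21.

\end{thebibliography}

\end{document}
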